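\documentclass[11pt,a4paper]{article}
\usepackage[margin=2.6cm]{geometry}
\usepackage{amsmath,amssymb,amsthm,enumerate}
\usepackage[colorlinks=true,citecolor=black,linkcolor=black,urlcolor=blue]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{definition}[theorem]{Definition}
\numberwithin{equation}{section}

\newcommand{\Pb}{\mathbb P}
\newcommand{\E}{\mathbb E}
\newcommand{\ch}{\operatorname{ch}}
\newcommand{\Gnp}{G_{n,p}}
\newcommand{\Gnd}{G_{n,d/n}}
\newcommand{\cP}{\mathcal P}
\newcommand{\cB}{\mathcal B}
\newcommand{\cD}{\mathcal D}
\newcommand{\be}{\mathbf e}
\newcommand{\bpsi}{\boldsymbol\psi}
\newcommand{\eps}{\varepsilon}
\renewcommand{\le}{\leqslant}
\renewcommand{\ge}{\geqslant}

\begin{document}

\title{Colouring random graphs: List colourings}
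\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
The choice number $\ch(G)$ of a graph $G$ is the least $k$ such that $G$ can be properly coloured whenever every vertex must take its colour from its own list of $k$ colours. It is never smaller than the chromatic number $\chi(G)$. For the random graph $\Gnp$, the two parameters were known to agree asymptotically for $p\ge n^{-1/3+o(1)}$. For sparser graphs the known bounds were a factor of two apart.

We prove that $\ch(\Gnp)\sim\chi(\Gnp)$ with high probability whenever $np\to\infty$ and $p\le0.99$, which answers a question going back to Alon, Krivelevich and Sudakov. For constant average degree $d$ we obtain a much sharper result: there is an absolute constant $C$ such that $\ch(\Gnd)\le k+1$ with high probability whenever $d\le(2k-1)\ln k-C$. Hence the choice number exceeds the chromatic number by at most two for every large $d$, and by at most one for all $d$ outside a set of density zero.

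The sharp bound follows from a general statement about constraint systems that we call \emph{stable}. Only a superexponentially small fraction of all sparse graphs carry a stable system with no approximate solution. This allows a second moment condition to be used even when the constraints are chosen after the graph has been revealed.
\end{abstract}

{\small\tableofcontents}

\section{Introduction}

Let $\Gnp$ be the random graph on $V=[n]$ in which the edges appear independently with probability $p$. A \emph{list assignment} $L$ gives each vertex $v$ of a graph $G$ a finite set $L(v)$ of colours. An \emph{$L$-colouring} picks a colour from each list so that adjacent vertices receive different colours. The \emph{choice number} $\ch(G)$ is the least $k$ such that $G$ has an $L$-colouring for every assignment of lists of size $k$. Taking all lists equal shows that $\ch(G)$ is at least the chromatic number $\chi(G)$. Throughout we write
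\[
d=np\qquad\text{and}\qquad b=1/(1-p),
\]
and we say that an event holds \emph{with high probability (whp)} if its probability tends to $1$ as $n\to\infty$.

\paragraph{Some History.}
The problem of finding $\chi(\Gnp)$ was posed by Erd\H os and R\'enyi~\cite{ER}, for constant $d$. By theorems of Bollob\'as~\cite{Bol} and {\L}uczak~\cite{Luc}, if $d\to\infty$ and $p\le0.99$ then whp
\begin{equation}\label{eq:chi}
\chi(\Gnp)\sim\frac{n}{2\log_b d}.
\end{equation}
Later work has used the second moment method to locate the chromatic number near the \emph{first moment threshold}, the least number of colours for which the expected number of colourings is large. For dense graphs, Heckel and Panagiotou~\cite{HP} did this with great precision by restricting attention to tame colourings. For constant $d$, the first moment threshold is essentially
\begin{equation}\label{eq:kd}
k_d=\min\{k\ge2: d<(2k-1)\ln k\},
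\end{equation}
and whp $\chi(\Gnd)\ge k_d$. Achlioptas and Naor~\cite{AN} showed that whp $\chi(\Gnd)\le k_d+1$. Coja-Oghlan and Vilenchik~\cite{CV} proved that $k$ colours suffice for $d\le(2k-1)\ln k-2\ln2-o_k(1)$. So whp $\chi(\Gnd)=k_d$ for all $d$ outside a set of density zero.

\paragraph{The Choice Number Problem.}
List colourings were introduced by Vizing~\cite{Viz} and by Erd\H os, Rubin and Taylor~\cite{ERT}, and the latter authors already asked about random graphs. In general $\ch(G)$ is not bounded by any function of $\chi(G)$. Alon~\cite{Alon92} showed that whp $\ch(G_{n,1/2})=o(n)$, and Kahn (see~\cite{Alon93}) showed that in fact $\ch(G_{n,1/2})\sim\chi(G_{n,1/2})$. Alon, Krivelevich and Sudakov~\cite{AKS} and Vu~\cite{Vu} proved that the two parameters also have the same order of magnitude in sparse random graphs. Since then it has been asked whether
\begin{equation}\label{eq:AKS}
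\ch(\Gnp)\sim\chi(\Gnp)\quad\text{whp, whenever } np\to\infty .
\end{equation}
Krivelevich~\cite{Kri} proved this for $p\ge n^{-1/4+\eps}$, and Krivelevich, Sudakov, Vu and Wormald~\cite{KSVW} for $p\ge n^{-1/3+\eps}$; see also~\cite{FMPP}.

To our knowledge, no upper bound below $(1+o(1))d/\ln d$, which is twice the chromatic number, was available for sparser graphs. For large constant $d$, bounds of this size come from results on graphs without short cycles~\cite{Kim,Mol}. The factor two is a familiar barrier. At about $d/\ln d$ colours the set of colourings shatters~\cite{ACO}, and the known local and algorithmic methods stop there; see~\cite{DMV} for recent work at this threshold.

The second moment method does pass this barrier, but only for one list assignment at a time, whereas the lists may be chosen after looking at the graph. Even with only $k+1$ colours in total there are $(k+1)^n$ assignments of lists of size $k$, far too many for the usual probability bounds.

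\paragraph{Our Results.}
Our main theorem shows that for constant $d$ the first moment threshold also governs the choice number.

\begin{theorem}\label{thm:main}
There is an absolute constant $C$ such that for every integer $k\ge3$ and every constant $0<d\le(2k-1)\ln k-C$, whp
\[
\ch(\Gnd)\le k+1 .
\]
\end{theorem}

The gaps between consecutive numbers $(2k-1)\ln k$ tend to infinity. So the lower bound $\chi\ge k_d$ immediately gives the following.

\begin{corollary}\label{cor:main}
For every sufficiently large constant $d$, whp
\[
k_d\le\chi(\Gnd)\le\ch(\Gnd)\le k_d+2 .
\]
For all $d$ outside a set of density zero in $(0,\infty)$, whp $\ch(\Gnd)\in\{k_d,k_d+1\}$, and in particular $\ch(\Gnd)\le\chi(\Gnd)+1$.
\end{corollary}

Thus a factor of two is replaced by a single extra colour. Our second theorem confirms~\eqref{eq:AKS}. Its proof is short and independent of the proof of Theorem~\ref{thm:main}.

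\begin{theorem}\label{thm:AKS}
If $np\to\infty$ and $p\le0.99$, then whp $\ch(\Gnp)\sim\chi(\Gnp)$.
\end{theorem}

Theorem~\ref{thm:main} rests on a general result, Theorem~\ref{thm:general}. It produces colourings with few monochromatic edges, with failure probability at most $e^{-Kn}$ for any constant $K$. This is small enough for a union bound over all ways in which the lists of adjacent vertices can intersect. The extra colour in Theorem~\ref{thm:main} is used only to repair a small set of vertices. We do not know whether it is needed. Nor do we know whether $\ch-\chi$ stays bounded when $d$ grows with $n$.

\paragraph{Outline.}
Section~\ref{sec:general} defines stable systems and states the general result, and Section~\ref{sec:prelim} collects auxiliary facts. In Section~\ref{sec:overview} we reduce the general result to a first and a second moment estimate, which are proved in Sections~\ref{sec:first} and~\ref{sec:second}. Section~\ref{sec:lists} shows that list assignments give stable systems. Theorems~\ref{thm:main} and~\ref{thm:AKS} are proved in Section~\ref{sec:proofs}. The appendix contains the proofs of the auxiliary facts.

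\section{Stable systems and the general result}\label{sec:general}

\subsection{Kernels and systems}

For a probability vector $x$ on a finite set $\Omega$, let
\[
D(x)=\sum_{a\in\Omega}x(a)\ln\big(|\Omega|x(a)\big)
\]
be its relative entropy with respect to the uniform distribution. Fix an integer $q\ge2$. We write $\pi$ for the uniform distribution on $[q]$, and $\cD$ for the set of probability distributions on $[q]^2$ with both marginals equal to $\pi$.

\begin{definition}
A \emph{kernel} is a non-negative $q\times q$ matrix $\psi$ in which every row and every column has average $1$. A \emph{system} $(\be,\bpsi)$ consists of ordered pairs $e_i=(u_i,v_i)\in V^2$ and kernels $\psi_i$, for $i\in[m]$. An assignment $\sigma\in[q]^V$ \emph{violates} the $i$th constraint if $\psi_i(\sigma_{u_i},\sigma_{v_i})=0$.
\end{definition}

The entries of a kernel are at most $q$. For vectors $x,y\in\mathbb R^q$ and probability distributions $\rho,\rho'$ on $[q]^2$, put
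\[
\psi(x,y)=\sum_{a,a'}x(a)y(a')\psi(a,a'),\qquad
\psi^{(2)}(\rho,\rho')=\sum_{a,c,a',c'}\rho(a,c)\rho'(a',c')\psi(a,a')\psi(c,c').
\]
The condition on the averages ensures that $\psi^{(2)}$ has no linear term at the uniform distribution. Weighting solutions for this purpose is an idea of Achlioptas and Peres~\cite{AP}.

\subsection{Stable systems}

An \emph{initial segment} of an ordering $i_1,\dots,i_m$ of $[m]$ is a set $\{i_1,\dots,i_t\}$ with $0\le t\le m$. We write $\ln^+x=\max(\ln x,0)$.

\begin{definition}\label{def:stable}
Let $\Delta\ge1$ and $\eta\in(0,1)$. A system is \emph{$(\Delta,\eta)$-stable} if all of the following hold.
\begin{enumerate}[a)]
\item Every vertex occurs at most $\Delta$ times among $u_1,v_1,\dots,u_m,v_m$.
\item For all $(\rho_v)_{v\in V}\in\cD^V$,
\[
\sum_{i\in[m]}\ln^+\psi_i^{(2)}(\rho_{u_i},\rho_{v_i})\le(1-\eta)\sum_vD(\rho_v).
\]
\item For at least half of the orderings of $[m]$, every initial segment $T$ has the following property: for all probability vectors $(x_v)_{v\in V}$ on $[q]$,
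\begin{equation}\label{eq:local}
\sum_vD(x_v)\le\eta n\quad\Longrightarrow\quad
\sum_{i\in T}\big(\psi_i(x_{u_i},x_{v_i})-1\big)\le(1-\eta)\sum_vD(x_v).
\end{equation}
\end{enumerate}
\end{definition}

Condition b) is the usual second moment inequality, except that each vertex has its own overlap matrix. Condition c) says that a slight bias in the colours of the vertices loses more in entropy than it gains along the edges. Stability is a deterministic property. For list assignments we will deduce it from the eigenvalues and the local sparsity of the graph, for all lists at once.

\subsection{The general result}

\begin{theorem}\label{thm:general}
Fix a finite set $\Psi$ of $q\times q$ kernels and constants $\Delta,K\ge1$ and $\eta,\eps\in(0,1)$. Let $n$ be large enough, let $m\le\Delta n$, and let $e_1,\dots,e_m$ be independent uniform elements of $V^2$. Then with probability at least $1-e^{-Kn}$ the following holds. For every $\bpsi\in\Psi^m$ such that $(\be,\bpsi)$ is $(\Delta,\eta)$-stable, some assignment violates at most $\eps n$ constraints.
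\end{theorem}

The probability bound is strong enough to cover all subgraphs of a random graph.

\begin{corollary}\label{cor:general}
Fix $\Psi,\Delta,\eta,\eps$ as above and a constant $d$. Whp, every $(\Delta,\eta)$-stable system with kernels in $\Psi$ whose pairs are orientations of distinct edges of $\Gnd$ has an assignment violating at most $\eps n$ constraints.
\end{corollary}

\begin{proof}
Call a graph bad if its edge set carries a counterexample. Reordering a system does not affect its stability, so a bad graph with $m$ edges gives at least $m!$ exceptional sequences in Theorem~\ref{thm:general}. Hence the expected number of bad subgraphs of $\Gnd$ is at most
\[
\sum_me^{-Kn}\frac{n^{2m}}{m!}\Big(\frac dn\Big)^m\le e^{(d-K)n}.
\]
Now take $K=d+1$.
\end{proof}

\section{Preliminaries}\label{sec:prelim}

The lemmas in this section are variants of standard results. They are proved in the appendix.

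\subsection{Entropy and correlations}

The function $D$ is convex. If $\pi_\Omega$ is the uniform distribution on $\Omega$, then
\begin{equation}\label{eq:pinsker}
\tfrac12\|x-\pi_\Omega\|_1^2\le D(x)\le|\Omega|\,\|x-\pi_\Omega\|_2^2 .
\end{equation}
For a probability measure $\mu$ on $[q]^V$, let $\mu_v$ be the law of $\sigma_v$. Let $c_\mu(u,v)$ be the total variation distance between the law of $(\sigma_u,\sigma_v)$ and $\mu_u\otimes\mu_v$, and put $c(\mu)=n^{-2}\sum_{u,v}c_\mu(u,v)$. The following `pinning lemma' appears in various forms in~\cite{Mon,RT,CKPZ}.

\begin{lemma}\label{lem:pin}
For every $\xi>0$ and every $\mu$ there is a set $U$ of at most $\lceil\xi^{-2}\ln q\rceil$ vertices such that $\sum_s\mu(\sigma_U=s)\,c\big(\mu(\,\cdot\mid\sigma_U=s)\big)\le\xi$.
\end{lemma}

\subsection{Small sets in random graphs}

Let $e(S)$ be the number of edges spanned by $S$. By the union bound, for $s\ge1$ and $x>0$,
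\begin{equation}\label{eq:dense}
\Pb\big(\Gnp\text{ has a set $S$ with }|S|=s,\ e(S)\ge xs\big)\le\Big[\frac{en}{s}\Big(\frac{esd}{2xn}\Big)^x\Big]^s .
\end{equation}
We call $U\cup S$ an \emph{$r$-enlargement} of $U$ if $S\cap U=\emptyset$, $1\le|S|\le r$ and $e(U\cup S)-e(U)>|S|$. In the rest of this section, $d$ is a sufficiently large constant and $G=\Gnd$.

\begin{lemma}\label{lem:sparse}
Fix $\iota\in(0,1]$ and an integer $r\ge2$. Whp all of the following hold.
\begin{enumerate}[a)]
\item If $|S|\le d^{-3/\iota}n$ then $e(S)\le(1+\iota)|S|$.
\item If $|S|\le2n/\ln^2d$ then $e(S)\le d|S|/(300\ln d)$.
\item Every set obtained from a set of size at most $d^{-10r}n$ by zero or more successive $r$-enlargements induces a $2$-degenerate graph.
\end{enumerate}
\end{lemma}

A $2$-degenerate graph can be coloured greedily from any lists of size three.

\subsection{Eigenvalues}

Let $B$ be the set of vertices of $G$ with degree greater than $1.01d$. Let $H$ be the graph on $V$ obtained by deleting all edges that meet $B$. Eigenvalues of a graph are those of its adjacency matrix.

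\begin{lemma}\label{lem:spec}
There is an absolute constant $C_0$ such that whp $|B|\le d^{-61}n$ and all of the following hold.
\begin{enumerate}[a)]
\item The largest eigenvalue of $H$ is at most $d+C_0$.
\item For every $X\subset V$, the largest eigenvalue of $H[X]$ is at most $d|X|/n+C_0\sqrt d$.
\item For at least half of the orderings of $E(H)$, every initial segment forms a graph with least eigenvalue at least $-C_0\sqrt d$.
\end{enumerate}
\end{lemma}

\section{Proof overview for Theorem~\ref{thm:general}}\label{sec:overview}

The plan is to add the constraints in random order and follow the total weight of all assignments. By Lemma~\ref{lem:pin}, at each time the assignments split into boundedly many `states', in most of which the colours of most pairs of vertices are nearly independent. The next constraint changes the weight of such a state very little, unless its marginals are biased.

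We control the bias in two steps. The second moment shows that a state of large weight has small bias. The first moment then shows that a small bias is at most proportional to the logarithmic weight lost so far. So the loss obeys a linear recursion, and since it starts near zero it remains near zero.

\subsection{Soft constraints}

Choose $\theta\in(0,1)$ such that $(1+\Delta\ln q)/\ln(1/\theta)\le\eps/3$, and replace every kernel $\psi$ by $\theta+(1-\theta)\psi$. This multiplies $\psi(x,y)-1$ by $1-\theta$ for probability vectors $x,y$. It multiplies $\psi^{(2)}(\rho,\rho')-1$ by $(1-\theta)^2$ for $\rho,\rho'\in\cD$. Hence stability is preserved.

From now until the end of Section~\ref{sec:second}, $\Psi$ is the set of modified kernels. Their entries lie in $[\theta,q]$, and a violated constraint has weight $\theta$. The pairs $e_i$ are random as in Theorem~\ref{thm:general}, $n$ is large, and constants may depend on $q,\Psi,\Delta,\eta,\theta,K$. For $T\subset[m]$ and non-empty $A\subset[q]^V$ let
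\[
w_T(\sigma)=\prod_{i\in T}\psi_i(\sigma_{u_i},\sigma_{v_i}),\qquad Z_T(A)=q^{-n}\sum_{\sigma\in A}w_T(\sigma),
\]
and let $\mu^{T,A}$ be the probability measure on $A$ proportional to $w_T$.

\subsection{Three estimates}

\begin{proposition}\label{prop:first}
For every $\delta>0$ there is $\xi_0>0$ such that with probability at least $1-e^{-Kn}$ the following holds for all $\bpsi\in\Psi^m$, $T$ and $A$. If $\mu=\mu^{T,A}$ satisfies $c(\mu)\le\xi_0$, then
\[
\ln Z_T(A)\le\sum_{i\in T}\ln\psi_i(\mu_{u_i},\mu_{v_i})-\sum_vD(\mu_v)+\delta n .
\]
\end{proposition}

For a partition $\cP$ of $V$, let $\cB(\cP)$ be the set of \emph{balanced} assignments. These are the assignments that use each colour $|P|/q\pm n^{2/3}$ times on each part $P$. If $\cP$ has boundedly many parts, then $Z_\emptyset(\cB(\cP))=1-o(1)$ by Chebyshev's inequality.

\begin{proposition}\label{prop:second}
For every $\delta_1>0$ there is $M$ such that with probability at least $1-e^{-Kn}$ the following holds for every $\bpsi\in\Psi^m$ for which $(\be,\bpsi)$ is $(\Delta,\eta)$-stable. There is a partition $\cP$ with at most $M$ parts such that, for all but a fraction $1/n$ of the orderings of $[m]$, every initial segment $T$ satisfies
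\begin{equation}\label{eq:global}
\ln Z_T(A)\le\delta_1n-\eta n\Big(\frac1{qn}\sum_vD\big(\mu^{T,A}_v\big)\Big)^2\qquad\text{for all non-empty }A\subset\cB(\cP).
\end{equation}
\end{proposition}

The third estimate says that few constraints join correlated vertices. Given $\xi>0$ and $\bpsi,\cP,T$, write $\mu^T=\mu^{T,\cB(\cP)}$. Apply Lemma~\ref{lem:pin} to $\mu^T$, choosing $U$ by some fixed rule. The values of $\sigma_U$ split $\cB(\cP)$ into boundedly many non-empty sets $A$, which we call the \emph{states} of $T$. Put
\[
\kappa_T(u,v)=\sum_A\mu^T(A)\,c_{\mu^{T,A}}(u,v)\in[0,1].
\]
This function depends only on $\cP$ and the constraints in $T$, and its average over $V^2$ is at most $\xi$. Let $i_1,\dots,i_m$ be a uniformly random ordering of $[m]$, and let $T_t=\{i_1,\dots,i_t\}$. We write $\E_{\rm ord}$ for expectation over the ordering alone, and set
\[
F(\bpsi,\cP)=\E_{\rm ord}\sum_{t<m}\kappa_{T_t}(e_{i_{t+1}}).
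\]

\begin{lemma}\label{lem:corr}
Fix $M$ and $\delta>0$. If $\xi$ is small enough, then with probability at least $1-e^{-Kn}$ we have $F(\bpsi,\cP)\le\delta n$ for all $\bpsi\in\Psi^m$ and all $\cP$ with at most $M$ parts.
\end{lemma}

\begin{proof}
Fix $\bpsi$, $\cP$ and the ordering. The pair $e_{i_{t+1}}$ is independent of the earlier pairs, and $\xi^{-x}\le1+x/\xi$ for $x\in[0,1]$. So $\xi^{-\kappa_{T_t}(e_{i_{t+1}})}$ has conditional expectation at most $2$. Multiplying over $t$ and applying Jensen's inequality to the ordering gives $\E\,\xi^{-F(\bpsi,\cP)}\le2^m$. By Markov's inequality and the union bound, the failure probability is at most $(2|\Psi|)^mM^n\xi^{\delta n}$.
\end{proof}

\subsection{Deduction of Theorem~\ref{thm:general}}

We choose the constants in the following order. Let
\[
\delta_1=\frac{\eta^3}{3q^2},\qquad C_1=\frac{4q\Delta}{\theta\eta\eps},\qquad \delta=\frac{\delta_1e^{-C_1\Delta}}{4(3+q/\theta)} .
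\]
Take $\xi_0$ from Proposition~\ref{prop:first} and $M$ from Proposition~\ref{prop:second}. Finally take $\xi$ small enough for Lemma~\ref{lem:corr}, with $\sqrt\xi\le\min(\xi_0,\delta/2)$. All three conclusions hold with probability at least $1-3e^{-Kn}$, which suffices because $K$ is arbitrary.

Fix such an $\be$, a $\bpsi$ for which the system is stable, and the partition $\cP$ from Proposition~\ref{prop:second}. Only the ordering is random from now on. We may assume that $m>\eps n$. Let
\[
m'=m-\lceil\eps n/2\rceil,\qquad \cB=\cB(\cP),\qquad f_t=-\frac1n\ln Z_{T_t}(\cB).
\]
Call a time $t$ \emph{good} if $f_t\le\delta_1$ and $T_t$ satisfies~\eqref{eq:local} and~\eqref{eq:global}.

Suppose that $t<m'$ is good, and write $T=T_t$. Call a state $A$ \emph{regular} if $\mu^T(A)\ge1/n$ and $c(\mu^{T,A})\le\sqrt\xi$. The other states have total probability at most $\sqrt\xi+o(1)\le\delta$. For a regular state we have $\ln Z_T(A)\ge-nf_t-\ln n\ge-2\delta_1n$. So~\eqref{eq:global} and the choice of $\delta_1$ give $\sum_vD(\mu_v^{T,A})\le\eta n$. We may therefore combine~\eqref{eq:local} with Proposition~\ref{prop:first}. Using $\ln x\le x-1$, we obtain
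\begin{equation}\label{eq:bias}
\eta\sum_vD\big(\mu_v^{T,A}\big)\le\delta n-\ln Z_T(A)\le(f_t+2\delta)n .
\end{equation}

For $i\notin T$, let $X_{t,i}=Z_{T\cup\{i\}}(\cB)/Z_T(\cB)\ge\theta$. This is the mean of $\psi_i(\sigma_{u_i},\sigma_{v_i})$ under $\mu^T$, so
\[
|X_{t,i}-1|\le q\kappa_T(e_i)+\sum_A\mu^T(A)\,\big|\psi_i\big(\mu^{T,A}_{u_i},\mu^{T,A}_{v_i}\big)-1\big| .
\]
For probability vectors $x,y$, the quantity $|\psi_i(x,y)-1|=|\psi_i(x-\pi,y-\pi)|$ is at most $q$. By~\eqref{eq:pinsker} it is also at most $q(D(x)+D(y))$. We use the first bound for irregular states. For regular states we use the second bound, together with~\eqref{eq:bias} and Definition~\ref{def:stable}a). This gives
\begin{equation}\label{eq:step}
\sum_{i\notin T}|X_{t,i}-1|\le q\sum_{i\notin T}\kappa_T(e_i)+q\Delta n\Big(\delta+\frac{f_t+2\delta}{\eta}\Big).
\end{equation}

Let $N$ be the first time that is not good, with $N=\infty$ if there is none, and define
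\[
S_t=f_0+2\delta+\frac1{\theta n}\sum_{j<\min(t,N)}|X_{j,i_{j+1}}-1| .
\]
This process is non-decreasing, and $2\delta\le S_0\le3\delta$. Since $-\ln x\le|x-1|/\theta$ for $x\ge\theta$, we have $f_t+2\delta\le S_t$ for $t\le N$. For $t<m'$, the next index is uniform among at least $\eps n/2$ remaining indices. Hence~\eqref{eq:step} yields
\[
\E_{\rm ord}S_{t+1}\le\Big(1+\frac{C_1}n\Big)\E_{\rm ord}S_t+\frac q{\theta n}\E_{\rm ord}\,\kappa_{T_t}(e_{i_{t+1}}).
\]
Iterating, and using $F(\bpsi,\cP)\le\delta n$, we get
\[
\E_{\rm ord}S_{m'}\le e^{C_1\Delta}(3+q/\theta)\delta=\delta_1/4 .
\]

So with probability at least $1/2-1/n-1/4>0$, all initial segments satisfy~\eqref{eq:local} and~\eqref{eq:global}, and $S_{m'}\le\delta_1$. For such an ordering $N>m'$, since otherwise $f_N\le S_N\le\delta_1$ and $N$ would be good. Thus $f_{m'}\le1$, and some $\sigma$ has $w_{T_{m'}}(\sigma)\ge e^{-n}$. If $\sigma$ violates $j$ constraints in $T_{m'}$, then $\theta^jq^{\Delta n}\ge e^{-n}$, so $j\le\eps n/3$. There are only $\lceil\eps n/2\rceil$ other constraints, and the theorem follows.\qed

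\section{The first moment}\label{sec:first}

In this section we prove Proposition~\ref{prop:first}. We apply Markov's inequality to $r$-tuples of assignments, where $r$ is a large constant. On taking $r$th roots, both the factor $e^{Kn}$ and the cost of the union bounds become negligible.

Let $\zeta>0$ be small. By compactness there is a finite set $Q$ of strictly positive probability vectors on $[q]$ such that every probability vector $x$ satisfies $x\le e^\zeta y$ entrywise for some $y\in Q$. This inequality implies
\begin{equation}\label{eq:net}
\|x-y\|_1\le2\zeta\qquad\text{and}\qquad\sum_ax(a)\ln y(a)\ge D(x)-\ln q-\zeta .
\end{equation}
For $\mathbf y=(y_v)\in Q^V$, write $\mathbf y(\sigma)=\prod_vy_v(\sigma_v)$. Call a tuple $(\sigma^1,\dots,\sigma^r)$ \emph{$\mathbf y$-typical} if for all $y\in Q$ and $a_1,\dots,a_r\in[q]$,
\begin{equation}\label{eq:typical}
\big|\{v: y_v=y,\ \sigma^1_v=a_1,\dots,\sigma^r_v=a_r\}\big|\le2e^{\zeta r}y(a_1)\cdots y(a_r)\,n .
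\end{equation}
For a typical tuple, a kernel $\psi$ and a uniform pair $(u,v)\in V^2$, summing over the possible values of $y_u$ and $y_v$ gives
\[
\E\prod_{l\le r}\frac{\psi(\sigma^l_u,\sigma^l_v)}{\psi(y_u,y_v)}\le4|Q|^2e^{2\zeta r}.
\]
The pairs $e_i$ are independent. So for fixed $\bpsi,T,\mathbf y$, the random variable
\[
Y=\sum_{(\sigma^1,\dots,\sigma^r)\ \mathbf y\text{-typical}}\ \prod_{l\le r}\frac{\mathbf y(\sigma^l)\,w_T(\sigma^l)}{\prod_{i\in T}\psi_i(y_{u_i},y_{v_i})}
\]
has expectation at most $(4|Q|^2e^{2\zeta r})^m$. There are $(2|\Psi|)^m|Q|^n$ choices of $\bpsi,T,\mathbf y$, and this number does not depend on $r$. We can therefore fix $r$ so large that, with probability at least $1-e^{-Kn}$,
\begin{equation}\label{eq:Yupper}
Y\le e^{3\zeta r\Delta n}\qquad\text{for all }\bpsi,T,\mathbf y .
\end{equation}

Assume~\eqref{eq:Yupper}, and let $\mu=\mu^{T,A}$ satisfy $c(\mu)\le\xi_0$. Choose $y_v\in Q$ with $\mu_v\le e^\zeta y_v$, and sample $\sigma^1,\dots,\sigma^r$ independently from $\mu$. The mean of the left-hand side of~\eqref{eq:typical} is at most half of the right-hand side. Its variance is at most $\sum_{u,v}rc_\mu(u,v)\le r\xi_0n^2$. Similarly, $\sum_l\ln\mathbf y(\sigma^l)$ has variance $O(r\xi_0n^2)$, where the constant depends only on $Q$, and~\eqref{eq:net} bounds its mean from below. So if $\xi_0$ is small enough, Chebyshev's inequality shows that with probability at least $1/2$ the tuple is typical and
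\[
\sum_l\ln\mathbf y(\sigma^l)\ge r\Big(\sum_vD(\mu_v)-n\ln q-2\zeta n\Big).
\]
Since $w_T(\sigma)=q^nZ_T(A)\mu(\sigma)$ for $\sigma\in A$, it follows that
\[
\frac1r\ln(2Y)\ge\ln Z_T(A)+\sum_vD(\mu_v)-2\zeta n-\sum_{i\in T}\ln\psi_i(y_{u_i},y_{v_i}).
\]
By~\eqref{eq:net}, $\ln\psi_i(y_{u_i},y_{v_i})\le\ln\psi_i(\mu_{u_i},\mu_{v_i})+4q\zeta/\theta$. Together with~\eqref{eq:Yupper}, this proves the proposition once $\zeta(3+3\Delta+4q\Delta/\theta)\le\delta$.\qed

\section{The second moment}\label{sec:second}

In this section we prove Proposition~\ref{prop:second}. For a given partition, Markov's inequality rules out an excess of correlated pairs of assignments only with a small exponential rate. But we need just one good partition. If there is none, then we can repeatedly refine the partition by a pair of assignments and collect a new excess each time. The use of many nearly orthogonal samples to strengthen a probability bound has a precedent in Subag's work on spin glasses~\cite{Sub}.

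\subsection{Finding the partition}

Let $\cP$ be a partition of $V$ and let $\sigma,\tau\in[q]^V$. For a vertex $v$, let $\rho_v$ be the empirical distribution of the pairs $(\sigma_u,\tau_u)$, where $u$ ranges over the part containing $v$. Define
\[
I_\cP(\sigma,\tau)=\sum_vD(\rho_v),\qquad
W_{\cP,T}(\sigma,\tau)=\prod_{i\in T}\frac{\psi_i(\sigma_{u_i},\sigma_{v_i})\,\psi_i(\tau_{u_i},\tau_{v_i})}{\psi_i^{(2)}(\rho_{u_i},\rho_{v_i})},
\]
\[
Y_T(\cP)=q^{-2n}\sum_{\sigma,\tau}e^{I_\cP(\sigma,\tau)}W_{\cP,T}(\sigma,\tau),\qquad
Y(\cP)=\sum_{T\subset[m]}\binom m{|T|}^{-1}Y_T(\cP).
\]

\begin{lemma}\label{lem:partition}
There is a constant $M$ such that, with probability at least $1-e^{-Kn}$, for every $\bpsi\in\Psi^m$ some partition $\cP$ with at most $M$ parts satisfies $Y(\cP)\le e^{\delta_1n}$.
\end{lemma}

\begin{proof}
Fix an integer $r>(K+1+\Delta\ln|\Psi|)/\delta_1$, let $M=q^{2r}$, and fix $\bpsi$. The proportion of pairs $(\sigma,\tau)$ with prescribed distributions $\rho_v$ is at most $\exp(-\sum_vD(\rho_v))$, by the usual entropy bound for multinomial coefficients. So if $\cP$ has at most $M$ parts, then
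\begin{equation}\label{eq:types}
\sum_T\binom m{|T|}^{-1}q^{-2n}\sum_{\sigma,\tau}e^{I_\cP(\sigma,\tau)}\le(m+1)(n+1)^{q^2M}.
\end{equation}

Consider a fixed sequence $(\sigma^l,\tau^l,T^l)_{l\le r}$. Let $\cP_1=\{V\}$, and obtain $\cP_{l+1}$ by splitting the parts of $\cP_l$ according to the values $(\sigma^l_v,\tau^l_v)$. We claim that
\begin{equation}\label{eq:meanone}
\E\prod_{l\le r}W_{\cP_l,T^l}(\sigma^l,\tau^l)=1 .
\end{equation}
By independence, it suffices to consider the factors belonging to one index $i$. Let $\mathcal F_l$ record which parts of $\cP_l$ contain $u_i$ and $v_i$. The $l$th factor is $\mathcal F_{l+1}$-measurable. Given $\mathcal F_l$, the vertices $u_i,v_i$ are independent and uniform in their parts. So the $l$th factor has conditional mean $1$, by the definition of $\psi_i^{(2)}$. This proves~\eqref{eq:meanone}.

Now let
\[
Y^*=\sum_{(\sigma^l,\tau^l,T^l)_{l\le r}}\ \prod_{l\le r}\binom m{|T^l|}^{-1}q^{-2n}e^{I_{\cP_l}(\sigma^l,\tau^l)}\,W_{\cP_l,T^l}(\sigma^l,\tau^l).
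\]
Summing in the order $l=r,r-1,\dots,1$, we see from~\eqref{eq:meanone} and~\eqref{eq:types} that $\E Y^*\le n^{O(1)}$. If $Y(\cP)>e^{\delta_1n}$ for every $\cP$ with at most $M$ parts, then the same order of summation gives $Y^*\ge e^{r\delta_1n}$. This has probability at most $n^{O(1)}e^{-r\delta_1n}$. A union bound over $\bpsi$ completes the proof.
\end{proof}

\subsection{Proof of Proposition~\ref{prop:second}}

Suppose that $(\be,\bpsi)$ is stable, and take $\cP$ from Lemma~\ref{lem:partition}. Note that $\cP$ does not depend on any ordering, and that $Y(\cP)=\E_{\rm ord}\sum_{t\le m}Y_{T_t}(\cP)$. So for all but a fraction $1/n$ of the orderings, every initial segment $T$ has
\begin{equation}\label{eq:YT}
Y_T(\cP)\le ne^{\delta_1n}.
\end{equation}

Let $\sigma,\tau\in\cB(\cP)$. On parts of size at least $n^{3/4}$, the marginals of $\rho_v$ are within $o(1)$ of $\pi$. By compactness, $\rho_v$ is then within $o(1)$ of $\cD$. The other parts contain $o(n)$ vertices and meet $o(n)$ of the pairs $e_i$. The functions $D$ and $\ln^+\psi_i^{(2)}$ are bounded and uniformly continuous. So Definition~\ref{def:stable}b) gives, uniformly in $\sigma$ and $\tau$,
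\[
\sum_{i\in T}\ln\psi_i^{(2)}(\rho_{u_i},\rho_{v_i})\le(1-\eta)I_\cP(\sigma,\tau)+o(n).
\]
Let $A\subset\cB(\cP)$ be non-empty, and write $\langle\cdot\rangle$ for the average over independent samples $\sigma,\tau$ from $\mu=\mu^{T,A}$. Restricting the sum in $Y_T(\cP)$ to $A^2$ and using Jensen's inequality, we obtain
\begin{equation}\label{eq:jensen}
\ln Y_T(\cP)\ge2\ln Z_T(A)+\eta\langle I_\cP(\sigma,\tau)\rangle-o(n).
\end{equation}

Let $\rho$ be the empirical distribution of $(\sigma_v,\tau_v)$ over all of $V$. By convexity and~\eqref{eq:pinsker},
\[
I_\cP(\sigma,\tau)\ge nD(\rho)\ge2n\Big(\sum_a\rho(a,a)-\frac1q\Big)^2 .
\]
Also, again by~\eqref{eq:pinsker},
\[
\Big\langle\sum_a\rho(a,a)-\frac1q\Big\rangle=\frac1n\sum_v\|\mu_v-\pi\|_2^2\ge\frac1{qn}\sum_vD(\mu_v).
\]
Hence $\langle I_\cP\rangle\ge2n\big(\frac1{qn}\sum_vD(\mu_v)\big)^2$. Together with~\eqref{eq:YT} and~\eqref{eq:jensen}, this gives~\eqref{eq:global}.\qed

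\section{List assignments are stable}\label{sec:lists}

\subsection{Setup}

Throughout this section $k$ is a large integer, $O(\cdot)$ and $o(\cdot)$ refer to $k\to\infty$, and
\begin{equation}\label{eq:param}
d=(2k-1)\ln k-C_0-28,\quad\Delta=1.01d,\quad\eta=k^{-10},\quad\gamma=\frac1{\ln^2d},\quad k'=k-\lceil2\sqrt k\rceil .
\end{equation}
Let $G$, $B$ and $H$ be as in Lemma~\ref{lem:spec}. We call a list assignment $L$ on a set $V'\subset V\setminus B$ \emph{admissible} if one of the following holds.
\begin{enumerate}[(i)]
\item All lists have size $q=k$.
\item All lists have size $q=k'$, and no colour lies in more than $(1-\gamma)n$ lists.
\end{enumerate}

We turn such an assignment into a system on the edges of $G[V']$. Vertices outside $V'$ are unconstrained. They only add non-negative terms to the right-hand sides in Definition~\ref{def:stable}, so we ignore them. Let $\mathbf 1_a$ be the unit vector of the colour $a$, and let $\pi_v$ be the uniform distribution on $L(v)$. For an edge $uv$ with $|L(u)\cap L(v)|=j$, and for $a\in L(u)$ and $a'\in L(v)$, put
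\begin{equation}\label{eq:kernel}
\psi_{uv}(a,a')=1-\alpha_{uv}\langle\mathbf 1_a-\pi_u,\mathbf 1_{a'}-\pi_v\rangle,\qquad
\alpha_{uv}=\frac{q^2}{q^2-2q+j}\in\Big[1,1+\frac3q\Big].
\end{equation}
All rows and columns have average $1$. The inner product equals $1/\alpha_{uv}$ if $a=a'$, and it is at most $1/q$ otherwise. So $\psi_{uv}$ is a kernel which vanishes exactly when $a=a'$.

Once each list is identified with $[q]$, the kernel depends only on which elements of the two lists coincide. Hence all these kernels lie in a finite set $\Psi$ depending only on $q$, however many colours are used in total.

For distributions $\rho_v$ on $L(v)^2$ with uniform marginals, put $R_v=\rho_v-\pi_v\otimes\pi_v$. Expanding~\eqref{eq:kernel} gives, for these and for probability vectors $x_v$ on $L(v)$,
\begin{equation}\label{eq:forms}
\psi_{uv}(x_u,x_v)=1-\alpha_{uv}\langle x_u-\pi_u,x_v-\pi_v\rangle,\qquad
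\psi^{(2)}_{uv}(\rho_u,\rho_v)=1+\alpha_{uv}^2\langle R_u,R_v\rangle .
\end{equation}

\begin{proposition}\label{prop:stable}
If $k$ is large enough, then whp the system of every admissible list assignment is $(\Delta,\eta)$-stable.
\end{proposition}

For the proof we assume that $G$ has the properties in Lemma~\ref{lem:spec}, and in Lemma~\ref{lem:sparse}a) with $\iota=1/2$. Condition a) of Definition~\ref{def:stable} is clear. For the other two conditions we use the function
\[
h(x)=(x+1/q)\ln(1+qx)-x,\qquad x\ge-1/q .
\]
Every probability vector $y$ on $[q]$ satisfies $D(y)=\sum_ah(y(a)-1/q)$. We have $h(0)=h'(0)=0$ and $h''(x)=1/(x+1/q)$. So $h\ge0$, and $h(x)/x^2$ is decreasing.

\subsection{An entropy inequality}

For a probability vector $y$ on $[q]$ let
\[
z(y)=\frac q{q-1}\|y-\pi\|_2^2=\frac{q\|y\|_2^2-1}{q-1}\in[0,1].
\]
For $\rho\in\cD$, let $z(\rho)$ be the average of $z(y)$ over the rows $y$ of the doubly stochastic matrix $q\rho$. Note that $D(\rho)$ is the average of $D(y)$ over the same rows. The next lemma plays the role of the optimisation over overlap matrices in~\cite{AN,CV}.

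\begin{lemma}\label{lem:entropy}
If $q$ is large enough, then every $\rho\in\cD$ satisfies, with $z=z(\rho)$,
\[
D(\rho)\ge z\Big(\ln q+\frac{1-z}{55}-\frac{12}q\Big).
\]
\end{lemma}

\begin{proof}
Call a row \emph{heavy} if it has an entry greater than $0.9$, and \emph{light} otherwise. For a light row $y$,
\[
D(y)\ge\frac{h(0.9)}{0.81}\|y-\pi\|_2^2\ge1.1\,z(y)\ln q .
\]
So $D(y)-z(y)\ln q\ge D(y)/11$ and $z(y)\le D(y)$.

Now let $y$ be a heavy row with largest entry $1-t$. Its entropy is at most $t\ln(eq/t)$, and $1-3t\le z(y)\le1-2t+2t^2$. Hence
\[
D(y)-z(y)\ln q\ge t\big((1-2t)\ln q+\ln(t/e)\big)\ge t-8/q .
\]
To check the last step, note that the bracket is at least $1$ if $q^{-1/2}\le t\le0.1$. If $t\le q^{-1/2}$, the bracket is at least $\ln(qt/e^2)$, and $t\ln(qt/e^3)\ge-e^2/q$.

Suppose there are $s$ heavy rows. Let $E$ be the sum of their values $t$, and let $F$ be the sum of $D(y)$ over the light rows. Since $qz\ge0.7s$, summing over all rows gives
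\begin{equation}\label{eq:rows}
qD(\rho)-qz\ln q\ge(E+F)/11-8s/q\ge(E+F)/11-12z .
\end{equation}

The largest entries of the heavy rows lie in $s$ distinct columns. As each column sums to $1$, the light rows have total mass at most $E$ in these columns. Let $y$ be a row with mass $w$ there. Apply the inequality $D(y)\ge\sum_ay(a)f(a)-\ln\sum_a\pi(a)e^{f(a)}$, with $f=-1$ on these columns and $f=0$ elsewhere. This gives $D(y)\ge-w+s/(2q)$. Summing over the light rows, we find $s(q-s)/q\le2(E+F)$.

Finally, $qz\le s+F$ and $1-z\le(q-s+3E)/q$. Therefore
\[
qz(1-z)\le F+s(q-s)/q+3E\le5(E+F),
\]
and the lemma follows from~\eqref{eq:rows}.
\end{proof}

\subsection{Verification of condition b)}

Let $z_v=z(\rho_v)$, and let $z_v(a)$ be the value of $z$ at row $a$ of $q\rho_v$. Row $a$ of $R_v$ has squared norm $z_v(a)(q-1)/q^3$. For an edge $uv$ put
\[
z_{uv}=\frac1q\sum_{a\in L(u)\cap L(v)}\sqrt{z_u(a)z_v(a)} .
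\]
By Cauchy--Schwarz, $z_{uv}\le\sqrt{z_uz_v}$ and $\langle R_u,R_v\rangle\le(q-1)z_{uv}/q^2$. Moreover $|L(u)\cap L(v)|\ge qz_{uv}$, so $\alpha_{uv}\le q/(q-2+z_{uv})$. By~\eqref{eq:forms},
\[
\psi^{(2)}_{uv}(\rho_u,\rho_v)\le1+\frac{(q-1)z_{uv}}{(q-2+z_{uv})^2}
=1+\frac{z_{uv}}q\Big(1+\frac{3-2z_{uv}}q+O(q^{-2})\Big).
\]
The logarithm of the right-hand side is $\frac{z_{uv}}q\big(1+(3-\frac52z_{uv})/q+O(q^{-2})\big)$. Hence
\begin{equation}\label{eq:edge}
\ln^+\psi^{(2)}_{uv}(\rho_u,\rho_v)\le\frac{1+O(q^{-2})}{q-1/2}\,z_{uv}\Big(1+\frac{3(1-z_{uv})}q\Big).
\end{equation}
Let $\Sigma$ be the sum of the left-hand side over all edges of $G[V']$.

In case (i), put $g_v=\sqrt{z_v}\,(1+3(1-z_v)/q)$. The function $z(1+3(1-z)/q)$ is increasing on $[0,1]$, and $1-\sqrt{z_uz_v}\le(1-z_u)+(1-z_v)$. So its value at $z_{uv}$ is at most $g_ug_v$. By Lemma~\ref{lem:spec}a) and~\eqref{eq:param},
\[
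\Sigma\le\big(1+O(q^{-2})\big)\frac{d+C_0}{2q-1}\sum_vg_v^2
\le\sum_vz_v\Big(\ln q+\frac{8(1-z_v)\ln q}q-\frac{13}q\Big).
\]
By Lemma~\ref{lem:entropy}, this is at most $(1-\eta)\sum_vD(\rho_v)$.

In case (ii), we treat each colour $a$ separately. Applying Lemma~\ref{lem:spec}b) to the set of vertices whose lists contain $a$, and summing over $a$, gives
\[
\sum_{uv}z_{uv}\le\tfrac12\big((1-\gamma)d+C_0\sqrt d\big)\sum_vz_v .
\]
Since $d\le(1+O(k^{-1/2}))\,2q\ln q$, it follows from~\eqref{eq:edge} that $\Sigma\le(1-\gamma/2)\ln q\sum_vz_v$. Lemma~\ref{lem:entropy} again gives the required bound.

\subsection{Verification of condition c)}

A uniform ordering of $E(H)$ induces a uniform ordering of the edges of $G[V']$. Passing to an induced subgraph does not decrease the least eigenvalue. So by Lemma~\ref{lem:spec}c), it suffices to prove~\eqref{eq:local} for every subgraph $T$ of $G[V']$ with least eigenvalue at least $-C_0\sqrt d$.

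Suppose that $\sum_vD(x_v)\le\eta n$, and fix a colour $a$. Let $y_v=x_v(a)-1/q$ if $a\in L(v)$, and let $y_v=0$ otherwise. We will show that
\begin{equation}\label{eq:onecolour}
-\sum_{uv\in T}\alpha_{uv}y_uy_v\le(0.9+o(1))\Lambda,\qquad\text{where }\Lambda=\sum_vh(y_v).
\end{equation}
By~\eqref{eq:forms}, summing~\eqref{eq:onecolour} over all colours gives~\eqref{eq:local}.

Let $S=\{v:y_v>q^{-3/4}\}$. The formulae for $h$ and $h''$ give
\begin{equation}\label{eq:hbounds}
h(y_v)\ge\tfrac15y_v\ln q\ge q^{-3/4}\quad(v\in S),\qquad h(y_v)\ge\tfrac14q^{3/4}y_v^2\quad(v\notin S).
\end{equation}
In particular, $|S|\le q^{3/4}\Lambda\le q^{3/4}\eta n$. Let $S'$ be the set of vertices outside $S$ with at least two $T$-neighbours in $S$. Edges inside $S$ contribute negatively to~\eqref{eq:onecolour}. There are three other kinds of edges.

\emph{Edges disjoint from $S$.} We use the least eigenvalue of $T$, the bound $0\le\alpha_{uv}-1\le3/q$, and~\eqref{eq:hbounds}. These edges contribute at most
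\[
\Big(C_0\sqrt d+\frac{3\Delta}q\Big)\sum_{v\notin S}y_v^2=o(\Lambda).
\]

\emph{Edges between $S$ and $S'$.} Suppose there are $e'$ of them. Since $|S\cup S'|\le(\Delta+1)|S|\le d^{-6}n$, Lemma~\ref{lem:sparse}a) gives $2|S'|\le e'\le\frac32(|S|+|S'|)$. Thus $e'\le6|S|$. Each of these edges contributes at most $2/q$, because $-1/q\le y_v\le1$ for all $v$. Their total is at most $12|S|/q=o(\Lambda)$.

\emph{Edges $uv$ with $u\in S$ and $v\notin S\cup S'$.} Let $\phi(w)=e^{-w}-1+w$. Differentiating shows that $\max_x(-wx-h(x))=\phi(w)/q$. Hence
\[
-\alpha_{uv}y_uy_v\le0.9\,h(y_v)+\frac{0.9}q\,\phi\Big(\frac{\alpha_{uv}y_u}{0.9}\Big)\le0.9\,h(y_v)+\frac{\min(0.4y_u,\,y_u^2)}q .
\]
The last step uses the convexity of $\phi$, the value $0.9\,\phi(1/0.9)=0.396\ldots$, and $\phi(w)\le w^2/2$ for $w\ge0$. Each $v$ lies in at most one edge of this kind. Each $u$ lies in at most $\Delta\le2.1q\ln q$ of them, and
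\[
2.1\ln q\cdot\min(0.4y_u,y_u^2)\le0.9\,h(y_u).
\]
For $y_u\le0.01$ this follows from~\eqref{eq:hbounds}. For $y_u>0.01$ it holds because $h(y_u)=(1-o(1))y_u\ln q$. So these edges contribute at most $0.9\Lambda$.

This proves~\eqref{eq:onecolour} and completes the proof of Proposition~\ref{prop:stable}.\qed

\section{Proof of Theorems~\ref{thm:main} and~\ref{thm:AKS}}\label{sec:proofs}

\subsection{Proof of Theorem~\ref{thm:main}}

By increasing $C$ we may assume that $k$ is large. By monotonicity we may take $d$ as in~\eqref{eq:param}, and we keep the notation of Section~\ref{sec:lists}. Let
\[
\ell=\lceil61\log_2d\rceil,\qquad r=2\lceil\Delta^\ell\rceil,\qquad\eps=d^{-10r}/r .
\]
Whp $G$ has the properties in Lemma~\ref{lem:spec} and Lemma~\ref{lem:sparse}, with part c) of the latter for both $6$-enlargements and $r$-enlargements. By Proposition~\ref{prop:stable} and Corollary~\ref{cor:general}, whp it also has the following property.
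\begin{itemize}
\item[$(*)$] For every admissible list assignment $L'$ on a set $V'$, there is a set $X_0$ of at most $\eps n$ vertices such that $G[V'\setminus X_0]$ has an $L'$-colouring.
\end{itemize}
Fix such a graph $G$ and an assignment $L$ of lists of size $k+1$. The rest of the argument is deterministic. It develops a recolouring idea of {\L}uczak~\cite{Luc2}.

Call a set $U$ \emph{closed} if it has no $6$-enlargement. By Lemma~\ref{lem:sparse}c), every set of size at most $d^{-60}n$ lies in a closed set that induces a $2$-degenerate graph. A closed set $U$ has the following property.
\begin{itemize}
\item[$(**)$] A vertex at distance $i\in\{1,2,3\}$ from $U$ has exactly one neighbour at distance at most $i$ from $U$.
\end{itemize}
To see this, take a breadth-first forest rooted at $U$. A second such neighbour would give an edge outside the forest. The forest paths from its two ends to $U$ would then form a $6$-enlargement.

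\paragraph{Case 1: no colour lies in more than $(1-\gamma)n$ lists.}
Reserve each colour independently with probability $k^{-1/2}$. By Chernoff's bound, a given list contains between $4$ and $2\sqrt k$ reserved colours with probability at least $1-d^{-61}$. Fix an outcome in which this fails for at most $d^{-61}n$ vertices. Let $U$ be a closed set containing these vertices and $B$, with $G[U]$ $2$-degenerate.

Colour $G[U]$ from its lists. By $(**)$, this removes at most one colour from the list of each vertex in $V'=V\setminus U$. So each of these vertices retains $k'$ unreserved colours and three reserved ones. The unreserved colours give an admissible assignment of type (ii), and $(*)$ colours $G[V'\setminus X_0]$ with them. The graph $G[X_0]$ is $2$-degenerate, so we can colour it with the reserved colours.

\paragraph{Case 2: some colour $c$ lies in more than $(1-\gamma)n$ lists.}
We keep $c$ for the repair. The difficulty comes from the set $W=\{v:c\notin L(v)\}$, which has size less than $\gamma n$ but is otherwise arbitrary.

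\emph{Step 1: levels.} Let $V_0=V$, and let $V_{i+1}$ be the set of vertices with more than $k/4$ neighbours in $W\cap V_i$. By induction these sets are nested. The \emph{level} of a vertex $v\notin V_\ell$ is the largest $i$ with $v\in V_i$. Thus $v$ has at most $k/4$ neighbours in $W$ whose level is at least its own.

We claim that $|V_{i+1}|\le s/2$, where $s=|W\cap V_i|$. Otherwise $s\ge1$, and we can add $\lceil s/2\rceil$ vertices of $V_{i+1}$ to $W\cap V_i$. The resulting set has size at most $2s\le2\gamma n$ and spans at least $ks/16$ edges. This contradicts Lemma~\ref{lem:sparse}b), since $d/(300\ln d)\le k/100$. It follows that $|V_\ell|\le2^{-\ell}n\le d^{-61}n$.

\emph{Step 2: colouring almost all vertices.} Let $U\supset B\cup V_\ell$ be closed, with $G[U]$ $2$-degenerate. Colour $G[U]$ from its lists without using $c$. Let $U'$ be the set of vertices outside $U\cup W$ with a neighbour in $U$. It is independent by $(**)$, and we give all of it the colour $c$.

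Let $V'=V\setminus(U\cup U')$. A vertex of $V'\setminus W$ has no neighbour in $U$. A vertex of $V'\cap W$ has at most one, and its list contains $k+1$ colours other than $c$. So every $v\in V'$ has a list $L'(v)\subset L(v)\setminus\{c\}$ of size $k$ that avoids the colours of its neighbours in $U$. This assignment is admissible of type (i). By $(*)$, we obtain an $L'$-colouring of $G[V'\setminus X_0]$.

Call a vertex of $V'$ \emph{blocked} if it has a neighbour in $U'$. Call it \emph{flexible} if it is neither blocked nor in $W$. By $(**)$, a blocked vertex is at distance $2$ from $U$, and its neighbours in $V'$ are at distance $3$. Applying $(**)$ once more, every vertex of $V'$ has at most one blocked neighbour.

\emph{Step 3: the repair.} We now work inside $G[V']$, where all degrees are at most $\Delta$ and all levels are less than $\ell$. Call a set \emph{saturated} if, with each vertex $v$, it contains all neighbours of $v$ in $W$ of lower level. The smallest saturated set containing a given vertex is connected and has at most $\Delta^\ell$ vertices.

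Start with the smallest saturated set $X\supset X_0$, which has size at most $r\eps n=d^{-10r}n$. While there are two adjacent vertices outside $X$ that both have a neighbour in $X$, add them to $X$ and saturate again. The two vertices bring at least three new edges, and each further vertex brings at least one. So each step is an $r$-enlargement. When the process stops, $X$ is saturated, its neighbours outside $X$ form an independent set, and $G[X]$ is $2$-degenerate by Lemma~\ref{lem:sparse}c).

Uncolour $X$, and give the colour $c$ to every flexible neighbour of $X$ outside $X$. The partial colouring remains proper. A neighbour of $v\in X$ in $V'\setminus X$ that does not have colour $c$ is either blocked, or lies in $W$ and has level at least that of $v$. There are at most $k/4+1$ such neighbours. So at least three colours of $L'(v)$ are still available at $v$, and we can colour $G[X]$.

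In both cases $G$ has an $L$-colouring.\qed

\subsection{Proof of Theorem~\ref{thm:AKS}}

In this subsection $G=\Gnp$ with $d=np\to\infty$ and $p\le0.99$. Fix $\eps\in(0,1/12)$, and put
\[
\omega=\ln d,\qquad a=2\log_bd,\qquad s=\lceil n/\omega^4\rceil,\qquad t=\lceil n/\omega^9\rceil .
\]
Note that $n/a=\Theta(d/\omega)$. By~\eqref{eq:chi}, it suffices to show that whp $\ch(G)\le(1+6\eps)n/a$.

The key step is to find large independent sets in \emph{all} sets of $s$ vertices. We use Finner's inequality~\cite{Fin}, a weighted form of Shearer's lemma, in the following form. Suppose that each event $\mathcal E_j$ is determined by a subset of a family of independent random variables, and that each variable lies in at most $R$ of these subsets. Then $\Pb(\bigcap_j\mathcal E_j)\le\prod_j\Pb(\mathcal E_j)^{1/R}$.

\begin{lemma}\label{lem:hereditary}
Whp, every set of $s$ vertices of $G$ contains an independent set of size at least $(1-3\eps)a$.
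\end{lemma}

\begin{proof}
Let $Y$ be the largest number of vertices of $G_{t,p}$ that can be properly coloured with $\lfloor(1+\eps)t/a\rfloor$ colours. Since $\ln(tp)\sim\ln d$, it follows from~\eqref{eq:chi} that whp $Y=t$. So $\E Y\ge(1-\eps/2)t$. Changing the edges at one vertex changes $Y$ by at most $1$. By the Azuma--Hoeffding inequality, $Y\ge(1-\eps)t$ with probability at least $1-e^{-\eps^2t/8}$. In that case some colour class has size at least $(1-3\eps)a$.

If a set of $s$ vertices has no such independent set, then none of its $\binom st$ subsets of size $t$ has one. Each pair of its vertices lies in $\binom{s-2}{t-2}\le(t/s)^2\binom st$ of these subsets. By Finner's inequality, the probability of this event is at most
\[
\exp\Big(-\frac{\eps^2t}8\cdot\frac{s^2}{t^2}\Big)=\exp\big(-\Omega(\omega n)\big)=o(2^{-n}).
\]
A union bound over all sets of $s$ vertices completes the proof.
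\end{proof}

We also need that, for $x\in\{\omega^{-2},\omega^{-4}\}$, whp
\begin{equation}\label{eq:avdeg}
\text{every set of at most $xn$ vertices induces a graph of average degree at most $6xd$.}
\end{equation}
Indeed, by~\eqref{eq:dense} the probability that this fails for some set of size $j$ is at most $\big((e/x)2^{-3xd}\big)^j$, and the base tends to $0$.

Suppose that $G$ satisfies Lemma~\ref{lem:hereditary} and~\eqref{eq:avdeg}, and consider lists of size $\lfloor(1+6\eps)n/a\rfloor$. We begin with Kahn's procedure~\cite{Alon93}. While some colour lies in the lists of at least $s$ uncoloured vertices, give it to an independent set of at least $(1-3\eps)a$ of them and delete it from all lists. At most $(1+4\eps)n/a$ colours are deleted. So we may trim the lists of the remaining vertices to size $\ell=\lceil\eps n/a\rceil=\Theta(d/\omega)$. From now on we consider only these vertices. Each colour lies in at most $n/\omega^4$ of their lists.

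Call a colour $c\in L(v)$ \emph{crowded at $v$} if it lies in the lists of more than $\ell/12$ neighbours of $v$. By~\eqref{eq:avdeg}, each colour is crowded at a fraction at most $72d/(\omega^4\ell)=O(\omega^{-3})$ of the vertices whose lists contain it. Hence the set $X_0$ of vertices with more than $\ell/4$ crowded colours has size $O(n/\omega^3)$.

Starting from $X=X_0$, repeatedly add a vertex with more than $\ell/4$ neighbours in $X$. At most $|X_0|$ vertices are added. Otherwise we would pass through a set of size $2|X_0|\le n/\omega^2$ with average degree at least $\ell/4$, contrary to~\eqref{eq:avdeg}. By~\eqref{eq:avdeg} again, $G[X]$ has degeneracy at most $6d/\omega^2<\ell$, so we can colour it greedily.

Every vertex outside $X$ still has at least $\ell/2$ colours that are neither crowded at it nor used on its neighbours in $X$. Each of them lies in the lists of at most $\ell/12$ of its neighbours. By a theorem of Reed~\cite{Reed}, a list colouring exists if every colour of every vertex lies in the lists of at most $j$ of its neighbours and all lists have size at least $2ej$. Since $2e<6$, this completes the colouring.\qed

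\appendix
\section{Appendix: Omitted proofs}

\subsection{Proof of Lemma~\ref{lem:pin}}

Let $J=\lceil\xi^{-2}\ln q\rceil$, and choose vertices $v,u_1,\dots,u_J$ independently and uniformly. By the chain rule for mutual information,
\[
\sum_{j<J}I\big(\sigma_v;\sigma_{u_{j+1}}\mid\sigma_{u_1},\dots,\sigma_{u_j}\big)\le\ln q .
\]
So for some $j<J$ and some $U=\{u_1,\dots,u_j\}$, the average of $I(\sigma_u;\sigma_v\mid\sigma_U)$ over $(u,v)\in V^2$ is at most $\xi^2$. The lemma follows from Pinsker's and Jensen's inequalities.\qed

\subsection{Proof of Lemma~\ref{lem:sparse}}

For a), take $x=1+\iota$ in~\eqref{eq:dense}. The bracket equals $e(ed/2x)^{1+\iota}(s/n)^\iota\le\frac12d^3(s/n)^\iota$. This is at most $1/2$ in the stated range, and it tends to $0$ for each fixed $s$. So the sum over $s$ is $o(1)$.

For b), take $x=d/(300\ln d)$. In the stated range we have $esd/(2xn)=150e(s/n)\ln d\le(s/n)^{1/3}$. So the bracket is at most $s/n$, and again the sum is $o(1)$.

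For c), apply a) with $\iota=1/(3r)$. It shows that sets of size at most $d^{-9r}n$ induce $2$-degenerate graphs. It also shows that the empty set has no $r$-enlargement. So suppose that the initial set has size $s_0\ge1$. After $2s_0$ enlargements, the set would have size $s\le(2r+1)s_0\le d^{-9r}n$. It would span at least $(s-s_0)+2s_0>(1+\iota)s$ edges, which is impossible. Hence there are fewer than $2s_0$ enlargements, and the final set has size at most $d^{-9r}n$.\qed

\subsection{Proof of Lemma~\ref{lem:spec}}

The empirical degree distribution of $G$ and its mean converge in probability to those of the Poisson distribution with mean $d$. Since $d$ is large, whp $|B|\le d^{-61}n$ and $G$ has average degree at most $d+1$.

We use the following case of a theorem of Le, Levina and Vershynin~\cite[Theorem~1.1]{LLV}. Let $J$ be the all-ones matrix and let $d'\ge1$. With probability at least $1-n^{-4}$, the graph $G_{n,d'/n}$ has this property: if deleting all edges that meet some set of at most $10n/d'$ vertices leaves a graph with maximum degree at most $\Delta'$ and adjacency matrix $A$, then
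\[
\|A-(d'/n)J\|=O\big(\sqrt{d'}+\sqrt{\Delta'}\big).
\]
The implied constant is absolute.

Give the edges of $G$ independent uniform labels in $[0,1]$. The edges with label at most $x$ form a copy of $G_{n,xd/n}$. Let $A_x$ be the adjacency matrix of those among them that belong to $H$. By a union bound there is an absolute constant $C'$ such that whp
\begin{equation}\label{eq:LLV}
\|A_x-(xd/n)J\|\le C'\sqrt d\qquad\text{for all multiples $x$ of $n^{-3}$ in }[10/d,1].
\end{equation}

The case $x=1$ gives b). For a), write a unit vector as $w=w'+y$, where $w'$ is constant and $y$ is orthogonal to the constant vectors. The bound on the average degree and~\eqref{eq:LLV} give
\[
\langle w,A_1w\rangle\le(1-\|y\|^2)(d+1)+3C'\sqrt d\,\|y\|\le d+1+\tfrac94C'^2 .
\]

For c), note that $J$ is positive semidefinite. So every $A_x$ in~\eqref{eq:LLV} has least eigenvalue at least $-C'\sqrt d$. For $x<10/d$ we have $\|A_x\|\le11+C'\sqrt d$, because the norm of a non-negative matrix is monotone in its entries. Whp any two labels are separated by a multiple of $n^{-3}$, so these bounds cover every initial segment of the ordering of $E(H)$ by labels. Given $G$, this ordering is uniform. By Markov's inequality, whp $G$ is such that the bounds hold for at least half of all orderings.\qed

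\end{document}
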